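\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Proof}{\noindent\textit{Proof.} }
\newcommand{\Remark}{\noindent\textit{Remark.} }
\newcommand{\qeda}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CE}{\mathcal E}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}

\title{\bf Uniqueness of boundary singularities of $p$-harmonic functions in Lipschitz and uniform domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $\Om$ be a bounded domain of $\R^N$, $N\ge2$, and let $1<p<\infty$. By a $p$-harmonic function in $\Om$ we mean a continuous $u\in W^{1,p}_{loc}(\Om)$ such that
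\begin{equation}\label{eq}
\int_\Om |Du|^{p-2}\langle Du,D\phi\rangle\,dx=0
\end{equation}
for every compactly supported Lipschitz function $\phi$. Given $a\in\partial\Om$, let $\CS_a$ be the set of $p$-harmonic functions which extend continuously to $\overline\Om\setminus\{a\}$ and are zero on $\partial\Om\setminus\{a\}$. We ask whether all the positive elements of $\CS_a$ are proportional. This is the Martin boundary problem for the $p$-Laplacian. For $p=2$ it was solved in Lipschitz domains by Hunt and Wheeden \cite{HW}, and in uniform domains by Aikawa \cite{Ai}.

When $p=N$ and $\partial\Om$ is $C^2$, Borghol and V\'eron \cite{BV} constructed a positive $u_{1,a}\in\CS_a$, characterized by its behaviour at $a$. They proved that any $u\in\CS_a$ with $|u|\le Mu_{1,a}$ is a multiple of $u_{1,a}$, provided $u_{1,a}$ has finitely many critical points \cite[Th. 3.2]{BV}. For every $p$, Lewis and Nystr\"om \cite{LN2} proved uniqueness of the positive singular function when $\Om$ is convex, or $C^1$, or Lipschitz and sufficiently flat at $a$. The case of an arbitrary point of a Lipschitz boundary was left open. Uniqueness is also known in circular cones \cite{ALV}, and among separable solutions in Lipschitz cones \cite{GV}.

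The boundary Harnack principle holds in Lipschitz domains \cite{LN1} and, by a recent theorem of Hara \cite{Ha}, in uniform domains. It shows that two positive elements of $\CS_a$ are comparable. The difficulty is to pass from comparability to proportionality. The equation for the difference of two solutions degenerates at their critical points, and the strong comparison principle is an open problem when $N\ge3$, $p\ne2$.

We work under either of the following assumptions (the definitions are recalled in Section 2).
\begin{itemize}
\item[(L)] $\Om$ is a Lipschitz domain and $1<p<\infty$.
\item[(U)] $\Om$ is a uniform domain with uniformly $N$-thick complement, and $p\ge N$.
\end{itemize}
The Lipschitz constant in (L) is arbitrary. The geometric condition in (U) is satisfied by every NTA domain, so the boundary may be fractal. Our main result is the following.\medskip

\noindent{\it Assume {\rm(L)} or {\rm(U)}. For every $a\in\partial\Om$ there is a positive function $u_a\in\CS_a$, and every nonnegative $u\in\CS_a$ has the form
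\begin{equation}\label{main}
u=ku_a
\end{equation}
with $k\ge0$.}\medskip

\noindent Solutions which change sign are classified without any hypothesis on critical points.\medskip

\noindent{\it Assume {\rm(L)} or {\rm(U)}. If $u\in\CS_a$ and $|u|\le Mu_a$ for some $M$, then \eqref{main} holds with $k\in\R$.}\medskip

\noindent It follows that the $p$-Martin boundary of $\Om$ is homeomorphic to $\partial\Om$. In particular, for $N$-harmonic functions the classification of \cite{BV} extends from $C^2$ domains to all NTA domains. We do not settle the case of a general uniform domain when $p<N$, $p\ne2$.

The proof uses no information on the size of the critical set. If $u,v\in\CS_a$ and $g=|Du|+|Dv|$, then $u-\ell v$ solves a linear equation with weight $g^{p-2}$. A cut-off which is a function of $v$ turns this weight into $g^p$, and the measure $g^pdx$ satisfies a Sobolev inequality. We can therefore run a De Giorgi iteration on the sublevel sets of $v$. Its smallness threshold does not depend on the distance between the levels of $u/v$ being compared, and this allows us to conclude by the pigeonhole principle.

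Several ingredients have precedents. Sobolev inequalities weighted by powers of $|Du|$ go back to Damascelli and Sciunzi \cite{DS}, and the range of exponents in Lemma \ref{sob} is that of Sarsa's second order estimate \cite{Sa}. A De Giorgi iteration on the levels of a quotient, combined with a Hardy inequality, is the basis of \cite{Ha}; its constants depend on the distance between the levels. The use of dyadic level sets of a positive solution comes from the box argument, as in \cite{Ai}.

Section 2 contains the construction of the singular functions, Section 3 the estimates for the difference of two of them, and Section 4 the classification.

\section{Construction of singular $p$-harmonic functions}

From now on (L) or (U) holds. We take $a=0$ and write $B_r=B_r(0)$ and $\rho(x)=\operatorname{dist}(x,\partial\Om)$. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $N$, $p$ and $\Om$.

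The domain $\Om$ is \emph{uniform} if, for some $\kappa\ge1$, any $x,y\in\Om$ are joined by a curve in $\Om$ of length at most $\kappa|x-y|$, each point $z$ of which is within arc length $\kappa\rho(z)$ of an endpoint. Since $\rho$ and $|\cdot|$ are $1$-Lipschitz and $\rho(z)\le|z|$, such a curve satisfies
\begin{equation}\label{curve}
2\kappa\rho(z)\ge\min\{\rho(x),\rho(y)\},\qquad 2\kappa|z|\ge\min\{|x|,|y|\}.
\end{equation}
The complement of $\Om$ is \emph{uniformly $N$-thick} if
$\operatorname{cap}_N(\overline B_r(\xi)\setminus\Om,B_{2r}(\xi))\ge c$ for $\xi\in\partial\Om$ and $0<r\le\diam\Om$. Lipschitz domains have both properties. For such $\xi$ and $r$, the set $\Om\cap B_r(\xi)$ contains a point where $\rho\ge cr$. When $\xi=0$ we denote this point by $A_r$.

Recall that $p$-harmonic functions are $C^1$, are smooth away from their critical points, and satisfy the Harnack inequality and the interior gradient estimate \cite{HKM,To}. We shall also use the following known facts, with fixed exponents $0<\alpha\le1\le K$.
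\begin{itemize}
\item[(P1)] If $v>0$ is $p$-harmonic in $\Om$, Harnack chains along the above curves give
\[
v(x)\le C\Big(1+\frac{|x-y|}{\min\{\rho(x),\rho(y)\}}\Big)^Kv(y).
\]
\item[(P2)] The boundary is porous, so $|\{x\in\Om\cap B_{2r}:\rho(x)<\delta r\}|\le C\delta^\alpha r^N$ for $\delta>0$ and $r\le\diam\Om$ (a proof is given in \cite[Section 2]{Ha}).
\item[(P3)] The complement is uniformly $p$-thick. Hence every boundary point is regular, and if $v\ge0$ is $p$-harmonic in $\Om\cap B_R(\xi)$ and vanishes continuously on $\partial\Om\cap B_R(\xi)$, where $\xi\in\partial\Om$ and $R\le\diam\Om$, then
\[
v(x)\le C\big(|x-\xi|/R\big)^\alpha\sup_{\Om\cap B_R(\xi)}v\qquad\text{in }\Om\cap B_R(\xi)
\]
\cite[Th. 6.18]{HKM}.
\item[(P4)] Under (L) there is $r_0>0$ such that, if $v$ is as in (P3), $v>0$ and $R\le r_0$, then $|Dv|\ge cv/\rho$ in $\Om\cap B_{cR}(\xi)$ \cite[Lemma 4.28]{LN2}.
\end{itemize}
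We assume $r_0\le\diam\Om$, and under (U) we set $r_0=\diam\Om$. The first lemma is a Carleson estimate (compare \cite{AS}).

\begin{lemma}\label{growth}
Let $\ep\ge0$, and let $v>0$ be $p$-harmonic in $\Om$ and vanish continuously on $\partial\Om\setminus\overline B_\ep$. After decreasing $\alpha$ if necessary, we have for $8\ep<r\le r_0$ and $|x|\ge r/2$
\begin{equation}\label{gr}
c\Big(\frac{r\rho(x)}{|x|^2}\Big)^K\le\frac{v(x)}{v(A_r)}\le C\Big(\frac{r\rho(x)}{|x|^2}\Big)^\alpha .
\end{equation}
\end{lemma}
\Proof The lower bound follows from (P1). For $R>2\ep$ set $S(R)=\sup_{\Om\setminus B_R}v$, with $S(R)=0$ if this set is empty. By the maximum principle the supremum is attained on $\partial B_R$.

\emph{Step 1: $S(R)\le Cv(A_R)$.} Let $d(x)$ be the distance from $x$ to the complement of the annulus $\{R/2<|x|<2R\}$. Let $z$ maximize $vd^K$ over the part of $\Om$ in this annulus. Then $v\le2^Kv(z)$ in $\Om\cap B_{d(z)/2}(z)$, so (P3) forces $\rho(z)\ge c\,d(z)$. By (P1), $v(z)d(z)^K\le CR^Kv(A_R)$. The claim follows because $d=R/2$ on $\partial B_R$.

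\emph{Step 2: $S(R')\le(1-c)S(R)$ for $R'=LR$, with $L$ a large constant.} We may assume that $\Om$ meets $\partial B_{R'}$. The capacity $\operatorname{cap}_N(\overline B_{\theta R'},B_{2R'})$ tends to $0$ with $\theta$. By thickness there is therefore a fixed $\theta>0$ and a point $\xi\in\partial\Om$ with $\theta R'\le|\xi|\le R'$. Take $L=8\kappa/\theta$.

By (P3) there is a fixed $\delta\in(0,\theta/4)$ such that $v\le S(R)/2$ wherever $|x|\ge\theta R'/2$ and $\rho(x)\le\delta R'$. One such point $y\in B_{\delta R'}(\xi)$ has $\rho(y)\ge c\delta R'$. If $x\in\Om\cap\partial B_{R'}$ and $\rho(x)>\delta R'$, then by \eqref{curve} the curve from $y$ to $x$ stays at distance at least $cR'$ from $\partial\Om\cup B_R$. The Harnack inequality for $S(R)-v$ along this curve gives $S(R)-v(x)\ge cS(R)$. This proves the claim.

By (P3), $v(x)\le C(\rho(x)/|x|)^\alpha S(|x|/2)$. Steps 1 and 2 give
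\[
S(|x|/2)\le C(r/|x|)^\alpha S(r/4)\le C(r/|x|)^\alpha v(A_r).
\]
This proves the upper bound.\qeda

\begin{proposition}\label{exist}
Fix $x_0\in\Om$. Let $v_j>0$ be $p$-harmonic in $\Om$ and vanish continuously on $\partial\Om\setminus\overline B_{\ep_j}$, where $\ep_j\to0$ and $v_j(x_0)=1$. Then a subsequence converges locally uniformly in $\Om$ to a positive element of $\CS_0$. In particular $\CS_0$ contains a positive function.
\end{proposition}
\Proof By (P1) and interior estimates, a subsequence converges to a positive $p$-harmonic function. For each $r>0$, \eqref{gr} gives $v_j\le C(r)\rho^\alpha$ in $\Om\setminus B_r$ for large $j$, so the limit is in $\CS_0$. To obtain such a sequence, solve the Dirichlet problem with data $(\ep_j-|x|)_+$ and divide by the value at $x_0$.\qeda

Given a positive $v\in\CS_0$, put
\[
\Phi(r)=r^{N-p}v(A_r)^p .
\]
By (P1), $\Phi(r)$ and $\Phi(2r)$ are comparable, and
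\begin{equation}\label{Phi}
\Phi(\Lambda r)\ge c\Lambda^{-(K+1)p}\Phi(r)\qquad\text{for }\Lambda\ge1,\ \Lambda r\le r_0 .
\end{equation}
To \emph{normalize at scale} $r\le r_0$ means to replace $x$ by $x/r$ and to divide all the solutions by $v(A_r)$. This divides the $p$-energy by $\Phi(r)$, and it does not change the constants in the estimates above.

\begin{lemma}\label{energy}
Let $u,v\in\CS_0$ with $v>0$ and $|u|\le v$. For $r\le r_0$ and $s>0$,
\[
\int_{\Om\setminus B_r}|Du|^p\le C\Phi(r),\qquad
\int_{\{v<s\,v(A_r)\}\setminus B_r}|Du|^p\le Cs\,\Phi(r).
\]
\end{lemma}
\Proof Normalize at scale $r$. Let $\eta$ be a cut-off equal to $0$ in $B_{1/2}$ and to $1$ outside $B_1$, and let $T_s$ be the truncation at the levels $\pm s$. Test \eqref{eq} with $(u-T_\ep u)\eta^p$, which has compact support, and let $\ep\to0$. By \eqref{gr},
\[
\int|Du|^p\eta^p\le C\int v^p|D\eta|^p\le C .
\]
Testing with $(T_su-T_\ep u)\eta^p$ then gives
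\[
\int_{|u|<s}|Du|^p\eta^p\le ps\int|Du|^{p-1}\eta^{p-1}|D\eta|\le Cs .
\]
It remains to note that $\{v<s\}\subset\{|u|<s\}$.\qeda

\section{Estimates for the difference of two solutions}

\subsection{Weighted inequalities}

Set
\[
\sigma_0=\frac{(p-1)(N-2)}{N-1}.
\]
Then $\sigma_0<p-1$ for every $p$, and $\sigma_0\le p-2$ exactly when $p\ge N$.

\begin{lemma}\label{sob}
Let $u$ be $p$-harmonic in $\Om$, $\sigma>\sigma_0$, $1\le q<\infty$ and $(N-2)q\le N$. For every Lipschitz function $Z$ with compact support in $\Om$,
\begin{equation}\label{sob1}
\Big(\int\big(|Du|^\sigma Z^2\big)^q\Big)^{1/q}\le C\,|\{Z\ne0\}|^{\frac1q-1+\frac2N}\int|Du|^\sigma|DZ|^2,
\end{equation}
where $C=C(N,p,\sigma,q)$.
\end{lemma}
\Proof On the open set where $f=|Du|$ is positive, $u$ is smooth. There we put
\[
\nu=Du/f,\qquad H=\dv\nu,\qquad D\log f=T+\lambda\nu\ \text{ with }T\perp\nu .
\]
Then $T=(\nu\cdot D)\nu$, and the equation reads $H=-(p-1)\lambda$. The number $\operatorname{tr}((D\nu)^2)$ is the sum of the squares of the $N-1$ principal curvatures of the level set, so it is at least $H^2/(N-1)$. Therefore
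\[
\dv(T-H\nu)=\operatorname{tr}((D\nu)^2)-H^2\ge-\sigma_0(p-1)\lambda^2 .
\]
Let $F=(f^\sigma-\ep)_+$, with $\ep>0$. It vanishes near the critical set, so $F(T-H\nu)$, extended by zero, is locally Lipschitz in $\Om$. Where $F>0$,
\[
\langle DF,T-H\nu\rangle=\sigma f^\sigma\big(|T|^2+(p-1)\lambda^2\big).
\]
Since $f^\sigma\ge F$, we obtain
\[
\dv\big(F(T-H\nu)\big)\ge(\sigma-\sigma_0)F\big(|T|^2+(p-1)\lambda^2\big)\ge cF|D\log f|^2 .
\]
Multiply by $Z^2$ and integrate by parts. Use $|T-H\nu|\le C|D\log f|$ and the Cauchy--Schwarz inequality, and let $\ep\to0$. This gives
\[
\int_{f>0}f^{\sigma-2}|Df|^2Z^2\le C\int f^\sigma|DZ|^2 .
\]
Thus the Lipschitz function $\psi=(f^{\sigma/2}-\ep)_+Z$ satisfies $\int|D\psi|^2\le C\int f^\sigma|DZ|^2$. Apply the Sobolev inequality to $\psi$ and let $\ep\to0$.\qeda

In the rest of this section $u,v\in\CS_0$ and $v>0$. No constant will depend on $u$ or $v$. We set
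\[
g=|Du|+|Dv|,\qquad d\mu=g^p\,dx,\qquad \CE(Z)=\int\omega|DZ|^2dx,
\]
where $\omega=g^{p-2}$ on $\{g>0\}$ and $\omega=0$ on $\{g=0\}$. A function $Z$ is called \emph{admissible} if it is locally Lipschitz in $\Om$ and vanishes near $0$, if $Z/v$ is bounded, and if $\mu(\{Z\ne0\})<\infty$.

\begin{lemma}\label{basic}
Let $Z$ be admissible and $1/2\le|\ell|\le2$.
\begin{itemize}
\item[(i)] If $Z=(u-\ell v)_+\phi$ with $\phi$ bounded and locally Lipschitz, then $\CE(Z)\le C\int\omega(u-\ell v)_+^2|D\phi|^2$.
\item[(ii)] If $w=\ell v-u>0$ in $\Om$, then $\int\omega|D\log w|^2Z^2\le C\CE(Z)$.
\item[(iii)] If $|u|\le5v$ on $\{Z\ne0\}$, then $\int(Z/v)^2d\mu\le C\CE(Z)$.
\end{itemize}
\end{lemma}
\Proof Let $\psi_\ep=\min\{1,(v/\ep-1)_+\}$. Then $Z\psi_\ep$ has compact support, and
\[
\int\omega Z^2|D\psi_\ep|^2\le 4\,\|Z/v\|_\infty^2\,\mu(\{Z\ne0,\ v\le2\ep\})\to0 .
\]
By Fatou's lemma it suffices to treat compactly supported $Z$.

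The field $X=|Du|^{p-2}Du-|\ell Dv|^{p-2}\ell Dv$ is divergence free and satisfies
\[
\langle X,D(u-\ell v)\rangle\ge c\,\omega|D(u-\ell v)|^2,\qquad|X|\le C\omega|D(u-\ell v)| .
\]
Testing with $(u-\ell v)_+\phi^2$ gives (i), and testing with $Z^2/w$ gives (ii).

For (iii) put $\zeta=Z/v$. The equation for $v$, tested with $Z^2/v$, yields
\[
\int|Dv|^p\zeta^2\le2\int g^{p-1}|\zeta||DZ| .
\]
The equation for $u$, tested with $u\zeta^2$, yields
\[
\int|Du|^p\zeta^2\le10\int|Du|^{p-1}|\zeta|\big(|DZ|+|\zeta||Dv|\big).
\]
By Young's inequality and the first estimate, $\int g^p\zeta^2\le C\int g^{p-1}|\zeta||DZ|$. The Cauchy--Schwarz inequality concludes the proof.\qeda

Now normalize at a scale $r\le r_0$. By \eqref{gr}, $v\le C$ outside $B_1$, and
\begin{align}
v(x)\ge s,\ |x|\ge1\quad&\Longrightarrow\quad|x|\le Cs^{-1/\alpha},\quad\rho(x)\ge cs^{1/\alpha},\label{up}\\
v(x)\le s,\ 1\le|x|\le2\quad&\Longrightarrow\quad\rho(x)\le Cs^{1/K}.\label{down}
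\end{align}
Under (L), \eqref{down} and (P4) provide an integer $k_0\ge1$, independent of $r$, such that
\begin{equation}\label{nondeg}
\omega v^2\le C\rho^2g^p\qquad\text{on }\{v\le2^{-k_0},\ 1\le|x|\le2\}.
\end{equation}
Under (U) we take $k_0=1$; here $p\ge2$. In both cases
\begin{equation}\label{crude}
\omega v^2\le C(g^p+1)\qquad\text{on }\{v\le2^{-k_0},\ 1\le|x|\le2\}.
\end{equation}

The next lemma controls the errors caused by a cut-off in $v$ and by a cut-off in $|x|$.

\begin{lemma}\label{two}
There are $q>1$, $b>0$ and $\beta>0$ with the following property. Suppose that $u\le5v$ in $\Om$. Let $Z$ be admissible, with $Z=0$ in $B_1$ and $u\ge-v$ on $\{Z\ne0\}$, and let $S\subset\{Z\ge v\}$ be measurable. Then for $0<s\le2^{-k_0}$ and every $n>0$,
\begin{align}
\mu(S\cap\{v\ge s\})&\le C\big(s^{-b}\CE(Z)\big)^q,\label{vert}\\
\int_{S\cap B_2\cap\{v\le s\}}\omega v^2&\le C_n\big(s^\beta\CE(Z)+s^n\big).\label{lat}
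\end{align}
\end{lemma}
\Proof We first note that $g\le Cv/\rho$ on $\{Z\ne0\}$. Indeed, if $x$ belongs to this set, then $Cv(x)-u$ is nonnegative and $p$-harmonic in $B_{\rho(x)/2}(x)$, and its value at $x$ is at most $(C+1)v(x)$. The Harnack inequality and the gradient estimate apply to it, and to $v$.

Let $Z_s=Z\min\{1,(4v/s-1)_+\}$. It has compact support and equals $Z$ where $v\ge s/2$. By Lemma \ref{basic}(iii), $\CE(Z_s)\le C\CE(Z)$. By \eqref{up}, the set $\{Z_s\ne0\}$ has measure at most $Cs^{-N/\alpha}$, and $g\le Cs^{-1/\alpha}$ on it. Apply Lemma \ref{sob} to $u$ and to $v$. If $\sigma>\sigma_0$, $\sigma\ge p-2$ and $q$ is as in that lemma, we get
\begin{equation}\label{star}
\Big(\int_{S\cap\{v\ge s/2\}}(g^\sigma v^2)^q\Big)^{1/q}\le C_{\sigma,q}\,s^{-(\sigma-p+2)/\alpha}\,s^{-(N/q-N+2)/\alpha}\,\CE(Z).
\end{equation}
The choice $q=\min\{\frac p{p-1},\frac N{N-1}\}$ and $\sigma=p/q\ge p-1$ gives \eqref{vert}.

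Under (L), inequality \eqref{lat} follows from \eqref{down}, \eqref{nondeg} and the bound $\mu(S)\le C\CE(Z)$ given by Lemma \ref{basic}(iii).

Assume (U), and let $Y=S\cap B_2\cap\{s/2<v\le s\}$. Put $\beta=\alpha/(2KN)$. By \eqref{down} and (P2), $|Y|\le Cs^{2N\beta}$. We use \eqref{star} with a new exponent $q_1$ such that
\[
1-1/q_1\ge1/N,\qquad (N/q_1-N+2)/\alpha\le\beta/2 .
\]
One takes $q_1=N/(N-2)$ if $N\ge3$, and $q_1$ large if $N=2$.

Suppose $p>2$. Let $n'=n/(p-2)$ and $\sigma=p-2+\ep$, where $\ep>0$ is defined by $\ep(n'+1/\alpha)=\beta/2$. \emph{Since $p\ge N$, we have $\sigma>\sigma_0$.} Where $g\le s^{n'}$ we have $\omega\le s^n$, and elsewhere $\omega\le s^{-n'\ep}g^\sigma$. H\"older's inequality and \eqref{star} give
\[
\int_Y\omega v^2\le Cs^n+C_n\,s^{-n'\ep}\,|Y|^{1-1/q_1}\,s^{-\ep/\alpha-\beta/2}\,\CE(Z)\le C_n\big(s^n+s^\beta\CE(Z)\big).
\]
If $p=N=2$, then $\omega=1$ almost everywhere, and \eqref{star} holds with $\sigma=0$ by the usual Sobolev inequality. The same bound follows, without splitting $Y$. Replacing $s$ by $2^{-j}s$ and summing over $j\ge0$ proves \eqref{lat}.\qeda

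\subsection{The iteration}

In the variables normalized at scale $r$, let
\[
G_k=\{x\in\Om:\ v(x)<2^{-k},\ |x|>2-1/k\},\qquad k\ge1 .
\]
Let $\eta_k$ be the product of a piecewise linear function of $v$ and a piecewise linear function of $|x|$, chosen so that $0\le\eta_k\le1$, $\eta_k=1$ on $G_{k+1}$, $\eta_k=0$ outside $G_k$, and
\begin{equation}\label{eta}
|D\eta_k|\le\frac{2|Dv|}{v}\,\mathbf 1_{\{v\ge2^{-k-1}\}}+2k^2\,\mathbf 1_{B_2}.
\end{equation}
We write $G(r)$ for the set $G_{k_0+1}$ expressed in the original variables.

\begin{proposition}\label{DG}
There are $\ep_0>0$ and $n\ge1$, depending only on $N$, $p$ and $\Om$, with the following property. Let $\ell\in\R$ and $\tau>0$ satisfy
\begin{equation}\label{levels}
[\ell,\ell+\tau]\subset[-1,-\tfrac12]\cup[\tfrac12,1],\qquad u\le(\ell+8\tau)v\ \text{ in }\Om .
\end{equation}
Let $\chi:\Om\to[0,1]$ be locally Lipschitz, $\Lambda\ge1$ and $\Lambda r\le r_0$. If
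\begin{equation}\label{small}
\mu\big(\{u>\ell v,\ \chi>0\}\setminus B_r\big)\le\ep_0\Phi(r),\qquad
\int_{G(r)}\omega v^2|D\chi|^2\le\Lambda^{-n}\Phi(r),
\end{equation}
then
\begin{equation}\label{concl}
\mu\big(\{u>(\ell+\tau)v,\ \chi=1\}\setminus B_{\Lambda r}\big)\le C\Lambda^{-1}\Phi(\Lambda r).
\end{equation}
\end{proposition}
It is essential for what follows that $\ep_0$ does not depend on $\tau$.\medskip

\Proof Normalize at scale $r$. With $q$ and $b$ as in Lemma \ref{two}, fix $n\ge1$ such that
\[
q(n-b-1)\ge n+1,\qquad\alpha(n-1)\ge(K+1)p+1 .
\]
The number $\ep_0\le1$ will be chosen in Step 2. By \eqref{gr}, $v\le C_1\Lambda^{-\alpha}$ outside $B_\Lambda$, with $C_1\ge1$. Let $k$ be the largest integer such that $2^{-k-1}>C_1\Lambda^{-\alpha}$. If $k\le k_0$, then $\Lambda$ is bounded and \eqref{concl} follows from \eqref{small} and \eqref{Phi}. We may thus assume $k>k_0$. Since $2^k\le\Lambda$, the integral in \eqref{small} is at most $2^{-nk}$.

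\emph{Step 1: the recurrence.} For $j>k_0$ put $\theta_j=1-1/j$, $\ell_j=\ell+\theta_j\tau$, and
\[
Z_j=\tau^{-1}(u-\ell_jv)_+(\chi-\theta_j)_+\eta_j,\qquad
S_j=\{x\in G_j:\ u>\ell_jv,\ \chi>\theta_j\}.
\]
We have $0\le Z_j\le8v$, $\{Z_j\ne0\}\subset S_j$ and $\mu(S_j)\le\ep_0$, so $Z_j$ is admissible. By \eqref{levels}, $u\le5v$ in $\Om$ and $u\ge-v$ on $S_j$. Set $E_j=\CE(Z_j)$. Lemma \ref{basic}(i), \eqref{eta} and \eqref{small} give
\begin{equation}\label{rec0}
E_j\le C\Big(2^{-nk}+\mu\big(S_j\cap\{v\ge2^{-j-1}\}\big)+j^4\int_{S_j\cap B_2}\omega v^2\Big).
\end{equation}
In particular $E_j\le Cj^4$, by \eqref{crude}.

On $S_{j+1}$ we have $\eta_j=1$, and so $Z_j\ge(\theta_{j+1}-\theta_j)^2v\ge v/(4j^4)$. Apply Lemma \ref{two} to $Z=4j^4Z_j$ and $S=S_{j+1}$, with the exponent $n+1$ in \eqref{lat}. Inserting the result in \eqref{rec0} at the index $j+1$, we find
\[
E_{j+1}\le C\Big(2^{-nk}+\min\big\{\ep_0,(2^{(b+1)j}E_j)^q\big\}+j^{12}\big(2^{-\beta j}E_j+2^{-(n+1)j}\big)\Big).
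\]
Hence the numbers $e_j=2^{nj}E_j$ satisfy, for $k_0<j<k$,
\begin{equation}\label{rec}
e_{j+1}\le C_2\Big(1+\min\{2^{nj}\ep_0,\ 2^{-j}e_j^q\}+j^{12}2^{-\beta j}e_j\Big).
\end{equation}

\emph{Step 2: $e_k$ is bounded.} Choose, in this order:
\begin{itemize}
\item $j_1>k_0$ such that $C_2j^{12}2^{-\beta j}\le1/2$ for $j\ge j_1$;
\item $C_3\ge4C_2$ such that $e_j\le C_3$ for $k_0<j\le j_1$, using the bound $E_j\le Cj^4$;
\item $j_2\ge1$ such that $2^{-j_2}C_3^q\le1$, and then $\ep_0=2^{-nj_2}$.
\end{itemize}
If $j_1\le j<k$ and $e_j\le C_3$, the minimum in \eqref{rec} is at most $1$, so $e_{j+1}\le2C_2+C_3/2\le C_3$. By induction, $e_k\le C_3$.

\emph{Step 3: conclusion.} The set in \eqref{concl} is contained in $S_{k+1}$. By Lemma \ref{basic}(iii) and the choice of $k$,
\[
\mu(S_{k+1})\le Ck^8E_k\le C2^{-(n-1)k}\le C\Lambda^{-\alpha(n-1)} .
\]
The choice of $n$ and \eqref{Phi} give \eqref{concl}.\qeda

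\begin{corollary}\label{cor}
Assume \eqref{levels}. If $\mu(\{u>\ell v\}\setminus B_r)\le\ep_0\Phi(r)$ for a sequence of radii $r\to0$, then $u\le(\ell+\tau)v$ in $\Om$.
\end{corollary}
\Proof Let $O=\{u>(\ell+\tau)v\}$ and fix $R\le r_0$. Proposition \ref{DG}, with $\chi=1$ and $\Lambda=R/r\to\infty$, gives $\mu(O\setminus B_R)=0$. As $R$ is arbitrary, $Du=Dv=0$ in the open set $O$. On any component of $O$, the function $u-(\ell+\tau)v$ is then a positive constant. Such a component is closed in $\Om$, and so equals $\Om$. This is impossible since $v$ is not constant. Hence $O$ is empty.\qeda

\section{The classification theorem}

We first treat solutions, possibly of variable sign, which are dominated by a positive one.

\begin{theorem}\label{signed}
Assume {\rm(L)} or {\rm(U)}, and let $a\in\partial\Om$. If $u,v\in\CS_a$, $v>0$ and $|u|\le Mv$ for some $M$, then $u=kv$ for some $k\in[-M,M]$.
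\end{theorem}
\Proof Take $a=0$ and suppose that $h=u/v$ is not constant. After multiplying $u$ by a real number, we have
\[
\sup h=1,\qquad-1\le m:=\inf h<1 .
\]
By Lemma \ref{energy}, applied to $u$ and to $v$, there are constants $C_0$ and $s_0>0$ such that for all $r\le r_0$
\begin{equation}\label{mass}
\mu(\Om\setminus B_r)\le C_0\Phi(r),\qquad\mu\big(\{v<s_0v(A_r)\}\setminus B_r\big)\le\ep_0\Phi(r).
\end{equation}
Set $\Gamma(r)=\{v\ge s_0v(A_r)\}\setminus B_r$ and $c_1=1/(4\kappa)$.\smallskip

\emph{Step 1: Let $0<t\le1/2$ and $R\le r_0$. If $\Gamma(R)$ contains points $x,y$ with $h(x)\ge1-t/4$ and $h(y)\le1-t/2$, then}
\begin{equation}\label{cross}
\mu(W_t\setminus B_{c_1R})\ge c\,t^{(N+1)p}\Phi(R),\qquad W_t:=\{1-t/2<h<1-t/4\}.
\end{equation}
Normalize at scale $R$. By \eqref{up} and \eqref{curve}, $x$ and $y$ are joined by a curve $\gamma$ of length at most $C$, on which $\rho\ge c$ and $2c_1\le|z|\le C$. Let $\mathcal N$ be a neighbourhood of $\gamma$ of small fixed width, contained in $\Om\setminus B_{c_1}$. In $\mathcal N$ we have $v\ge c$ and $|Dh|\le g/v\le C$.

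If $|\zeta|<ct$ with $c$ small, then $h(x+\zeta)\ge1-5t/16$ and $h(y+\zeta)\le1-7t/16$. The integral of $|Dh|\mathbf 1_{W_t}$ along $\gamma+\zeta$ is therefore at least $t/8$. Integrating with respect to $\zeta$ gives
\[
c\,t^{N+1}\le\int_{\mathcal N\cap W_t}g\le C\mu(\mathcal N\cap W_t)^{1/p},
\]
which is \eqref{cross}.\smallskip

\emph{Step 2: For each $t\in(0,1/2]$ there are $\Lambda=\Lambda(t)\ge1$ and $t'\in(0,t/16)$ with the following property. If $R:=\Lambda r/c_1\le r_0$ and
\begin{equation}\label{gap}
\mu\big(\{1-t<h<1-t'\}\setminus B_r\big)\le\ep_0\Phi(r),
\end{equation}
then either $h<1-t/4$ on all of $\Gamma(R)$, or $h>1-t/2$ on all of $\Gamma(R)$.}

Since $\Phi(c_1R)\le C\Phi(R)$, we can fix $\Lambda$, independently of $r$, so that the right side of \eqref{concl} is smaller than the lower bound in \eqref{cross}. Define
\[
\chi=\min\Big\{1,\ \frac1{\log(t/(8t'))}\log^+\frac{1+t'-h}{2t'}\Big\}.
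\]
Then $\{\chi>0\}=\{h<1-t'\}$, and $\chi=1$ where $h\le1-t/4$.

Normalize at scale $r$. By \eqref{eta}, \eqref{crude} and \eqref{mass}, the function $Z=v\eta_{k_0}$ is admissible and $\CE(Z)\le C$. Moreover $Z=v$ on $G_{k_0+1}$. The function $w=(1+t')v-u$ is positive, and $\log(1+t'-h)=\log w-\log v$. Lemma \ref{basic}(ii) and \eqref{mass} thus give, in the original variables,
\[
\int_{G(r)}\omega v^2|D\chi|^2\le\frac{C\,\Phi(r)}{\log^2(t/(8t'))}.
\]
Fix $t'$, independently of $r$, so small that the right side is at most $\Lambda^{-n}\Phi(r)$.

If \eqref{gap} holds, Proposition \ref{DG} applies with $\ell=1-t$ and $\tau=t/2$. The set in \eqref{concl} then contains $W_t\setminus B_{c_1R}$. By the choice of $\Lambda$, inequality \eqref{cross} fails, and the alternative follows from Step 1.\smallskip

\emph{Step 3: End of the proof.} Put $t_1=(1-m)/4$ and $t_{i+1}=t_i'$, and fix an integer $I>C_0/\ep_0$. The sets
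\[
\{1-t_i<h<1-t_{i+1}\},\qquad1\le i\le I,
\]
are pairwise disjoint. By \eqref{mass}, for every $r\le r_0$ one of them satisfies \eqref{gap}. There is therefore a sequence $r\to0$ along which \eqref{gap} holds with the same $t=t_i$, and the same case of Step 2 occurs. The corresponding radii $R$ tend to $0$.

In the first case, $\{h>1-t/4\}$ does not meet $\Gamma(R)$. By \eqref{mass},
\[
\mu(\{h>1-t/4\}\setminus B_R)\le\ep_0\Phi(R).
\]
Corollary \ref{cor}, with $\ell=1-t/4$ and $\tau=t/8$, gives $h\le1-t/8$ in $\Om$. This contradicts $\sup h=1$.

In the second case, $\mu(\{h<1-t/2\}\setminus B_R)\le\ep_0\Phi(R)$ for the same reason. Apply Corollary \ref{cor} to $-u$, with $\ell=-1+t/2$ and $\tau=(1-m)/8$. Condition \eqref{levels} holds because $t/2+\tau\le1/2$ and $-h\le-m\le\ell+8\tau$. We obtain
\[
h\ge1-t/2-\tau\ge1-(1-m)/4\quad\text{in }\Om,
\]
which contradicts $\inf h=m<1$. Hence $h$ is constant.\qeda

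For positive solutions the domination hypothesis could be deduced from the boundary Harnack principles of \cite{LN1,Ha}. It also follows directly from Corollary \ref{cor}, as the next proof shows.

\begin{theorem}\label{positive}
Assume {\rm(L)} or {\rm(U)}, and let $a\in\partial\Om$. Any two positive elements of $\CS_a$ are proportional.
\end{theorem}
\Proof Let $u,v\in\CS_0$ be positive. Exchanging them if necessary, we have $u(A_r)\ge v(A_r)$ for a sequence $r\to0$. Normalize at such a scale, and let $\lambda\ge1$ and $O=\{\lambda u<v\}$. Apply the lower bound in \eqref{gr} to $u$ and the upper bound to $v$. On $O\setminus B_{1/2}$ this gives $\rho(x)/|x|^2\le C\lambda^{-1/K}$, and hence
\[
v<s:=C\lambda^{-\alpha/K}.
\]
Let $\eta$ be the cut-off used in Lemma \ref{energy}. Test the equation for $\lambda u$ with $(v-\lambda u-\ep)_+\eta^p$, and let $\ep\to0$. Young's inequality and Lemma \ref{energy}, applied to $v$ at half the radius, give
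\[
\int_O|\lambda Du|^p\eta^p\le C\int_O\big(|Dv|^p\eta^p+v^p|D\eta|^p\big)\le C(s+s^p).
\]
Thus, for a large $\lambda$ independent of $r$, the measure $\mu$ of the pair $(-\lambda u,v)$ satisfies $\mu(O\setminus B_r)\le\ep_0\Phi(r)$ along the sequence. Corollary \ref{cor}, applied to this pair with $\ell=-1$ and $\tau=1/2$, gives $v\le2\lambda u$. By Theorem \ref{signed}, $v$ is a multiple of $u$.\qeda

\begin{definition}
Fix $x_0\in\Om$. For $a\in\partial\Om$, we let $u_a$ be the only positive element of $\CS_a$ such that $u_a(x_0)=1$.
\end{definition}

A nonnegative element of $\CS_a$ is either positive or identically zero. The two statements of the introduction therefore follow from Proposition \ref{exist} and Theorems \ref{signed} and \ref{positive}.

\begin{corollary}
Assume {\rm(L)} or {\rm(U)}. The map $a\mapsto u_a$ is a homeomorphism of $\partial\Om$ onto its image, for the topology of locally uniform convergence in $\Om$.
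\end{corollary}
\Proof If $a_j\to a$, then by Proposition \ref{exist} and Theorem \ref{positive} every subsequence of $(u_{a_j})$ has a further subsequence converging to $u_a$. So the map is continuous. It is injective, because $\CS_a\cap\CS_{a'}=\{0\}$ for $a\ne a'$ by the maximum principle. Finally, $\partial\Om$ is compact.\qeda

\Remark When $p=N$ and $\partial\Om$ is $C^2$, the function $u_a$ is a multiple of $u_{1,a}$. Theorem \ref{signed} then shows that the assumption on critical points in \cite[Th. 3.2]{BV} is unnecessary. Some growth restriction on signed solutions is needed, as the tangential derivatives of the Poisson kernel of a ball with respect to its pole show for $p=2$.\medskip

\Remark In an NTA domain, the assumptions (L) and $p\ge N$ are used only to obtain \eqref{crude} and \eqref{lat}. Consequently, both theorems hold for every $p$ in any NTA domain where positive elements of $\CS_a$ satisfy $|Dv|\ge cv/\rho$ on $\{\rho(x)\le c|x-a|\le c^2\}$. Without such a bound, our proof of \eqref{lat} does not extend to all $p<N$, because $\sigma_0>p-2$ in that range. We do not know whether uniqueness holds in every NTA domain when $p<N$ and $p\ne2$.

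\end{document}
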